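\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{mathtools, amssymb, mathrsfs}
\usepackage{thmtools, thm-restate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks, hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\fppf}{\mathrm{fppf}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
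\newcommand{\bK}{\mathbf{K}}
\newcommand{\bO}{\mathbf{\Omega}}
\newcommand{\Cech}{\check{C}}
\newcommand{\mmu}{\boldsymbol{\mu}}
\DeclareMathOperator{\Pic}{\mathbf{Pic}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Computing Crystalline Cohomology in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm for the integral crystalline cohomology of a smooth projective variety $X\subset\PP^r$ over $\F_q$, in every degree and including the torsion. For fixed $r$, it runs in time polynomial in $\log q$ and in the degrees of the equations, uniformly in the characteristic $p$. Its dependence on $r$ is singly exponential, and $X$ need not lift to characteristic zero. In particular, the Betti numbers of $X$, the dimension of its Picard scheme, and whether that scheme is reduced can be found within this bound. Allowing time polynomial in $p$, we also compute Frobenius and the groups $H^i_\et(X_{\bar{\F}_q},\Z_p)$ and $H^i_\fppf(X,\mmu_{p^N})$ for all $i$. Finally, we compute compactly supported \'etale cohomology with $\Z/p^N$-coefficients for arbitrary quasi-projective varieties.
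\end{abstract}

\maketitle

\section{Introduction}

Crystalline cohomology, due to Grothendieck and Berthelot \cite{Ber74}, attaches finitely generated modules $H^i_\crys(X/W)$ over the Witt ring $W=W(k)$ to a smooth projective variety $X$ over a perfect field $k$ of characteristic $p$. At the prime $p$, it takes the place of integral singular cohomology. Away from $p$, \'etale cohomology with finite coefficients is computable in all degrees by Madore and Orgogozo \cite{MO}. At $p$, Kweon and Venkatesh \cite{KV} recently computed the torsion component $\Pic^\tau X$ of the Picard scheme, and deduced algorithms for $H^1_\et(X_{\bar k},\Z/p^N)$ and $H^1_\fppf(X_{\bar k},\mmu_{p^N})$, without an estimate of the running time. They note that no such algorithm had been established for $H^i_\et$ with $i>1$. They also note that the torsion of $H^2_\crys(X/W)$ is beyond the reach of the Picard scheme, because of its exotic part. In this paper we compute these theories in every degree, and we do so in polynomial time.

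Unless stated otherwise, $X\subset\PP^r_k$ is smooth and geometrically connected, and is given as a scheme by linearly independent forms of degree at most $\delta$, where $r,\delta\ge2$. All constants implied by $O(\cdot)$ are absolute and effective. The first main result determines the integral cohomology exactly.

\begin{restatable*}{theorem}{MainCrys}\label{thm:crys}
Let $k=\F_q$. A deterministic algorithm computes the rank and the elementary divisors of $H^i_\crys(X/W)$, for all $i$, in time $(\delta\log q)^{r^{O(1)}}$.
\end{restatable*}

For fixed $r$, this is polynomial in the size of the input, even when $p$ is large. It has the following consequence, whose statement does not involve crystalline cohomology.

\begin{restatable*}{corollary}{MainBetti}\label{cor:betti}
Let $k=\F_q$. In deterministic time $(\delta\log q)^{r^{O(1)}}$, one can compute the $\ell$-adic Betti numbers of $X$ for $\ell\neq p$, compute the dimension of $\Pic X$, and decide whether $\Pic X$ is reduced.
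\end{restatable*}

In characteristic zero, Scheiblechner \cite{Sch} computed the Betti numbers in singly exponential time through de Rham cohomology. In characteristic $p$, de Rham cohomology can be too large, and the excess is exactly accounted for by crystalline torsion. One can instead read the Betti numbers from the zeta function, but the algorithms of Lauder--Wan \cite{LW} and Harvey \cite{Harvey} are exponential in $\log p$. For the first Betti number of a variety that lifts to a number field, Roy, Saxena, and Venkatesh \cite{RSV} give a quantum polynomial-time algorithm, which also yields the corresponding factor of the zeta function. To our knowledge, a classical algorithm polynomial in both $\delta$ and $\log q$ was not known even for $b_1$ of a surface.

To pass from finite precision to an exact answer, one must know how large the torsion can be. This is the second main result.

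\begin{restatable*}{theorem}{MainTorsion}\label{thm:torsion}
Let $k=\F_q$ with $q=p^a$. The torsion of $H^*_\crys(X/W)$ is killed by $p^\varepsilon$ for some $\varepsilon\le a\,\delta^{r^{O(1)}}$.
\end{restatable*}

For varieties that lift, Gabber and Li \cite{GL} bound crystalline torsion in terms of the \'etale torsion of the lift. Theorem \ref{thm:torsion} requires no lift. Its proof follows the strategy of Gabber's theorem on $\ell$-adic torsion \cite{Gabber}, and uses an effective form of Deligne's gcd theorem \cite[4.5.1]{WeilII}. Effective forms were obtained in \cite{RSV, KVgcd} for reductions of varieties over number fields. We prove the form that we need without that hypothesis.

If we allow time polynomial in $p$, we also obtain Frobenius and the invariants derived from it.

\begin{restatable*}{theorem}{MainFrob}\label{thm:frobenius}
Let $k=\F_q$. A deterministic algorithm computes $H^i_\crys(X/W)/p^N$ together with its Frobenius endomorphism in time $(\delta Np\log q)^{r^{O(1)}}$.
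\end{restatable*}

\begin{restatable*}{theorem}{MainFlat}\label{thm:flat}
Let $k=\F_q$. A deterministic algorithm computes the groups
\[
H^i_\et(X_{\bar k},\Z_p),\qquad H^i_\fppf(X,\mmu_{p^N}),\qquad H^i_\et(X,W_N\Omega^j_{\log}),
\]
for all $i$ and $j$, in time $(\delta Np\log q)^{r^{O(1)}}$.
\end{restatable*}

For constant finite coefficients, smoothness and properness can both be dropped.

\begin{restatable*}{theorem}{MainEtale}\label{thm:etale}
Let $k_0$ be a finitely generated field of characteristic $p$. Let $Z'\subset Z\subset\PP^r_{k_0}$ be closed subschemes, given by a total of $s$ forms of degree at most $\delta$, and put $U=Z\setminus Z'$. There is an algorithm that computes the Galois module $H^i_c(U_{\bar k_0},\Z/p^N)$ for all $i$ and $N$. If $k_0=\F_q$, the underlying group is computed in deterministic time $(\delta Np\log q)^{(r+s)^{O(1)}}$.
\end{restatable*}

Crystalline cohomology is also computable over finitely generated fields (Theorem \ref{thm:general}). Earlier algorithms of these kinds include that of Booher \cite{Booher} for the crystalline cohomology of a curve with a suitable lift, that of Levrat and Mu\~noz-Bertrand \cite{LM} for the $\Z/p^N$-cohomology of a curve, and that of Kudo \cite{Kudo} for Frobenius on $H^i(X,\cO_X)$. We do not compute equations for $\Pic^\tau X$ or torsion prime to $p$. Nor do we compute the N\'eron--Severi group, for which the algorithm of \cite{PTL} assumes the Tate conjecture.

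The main tool is a sequence of lattices in the de Rham complex of $\PP^r_W$, obtained by adjoining divided powers of order at most $m$ of the equations of $X$. After inverting $p$, each lattice has the cohomology of $\PP^r$. Nevertheless, the classes modulo $p^N$ that survive from one lattice to a later one are exactly the crystalline classes of $X$, and the required $m$ grows only linearly with $N$. This matters because Theorem \ref{thm:torsion} forces $N$ to be polynomially large. Making the de Rham complex linear over $p^N$-th powers, for instance, would take exponential time. When $p\ge r+2N$, ordinary powers can be used in place of divided powers, and the factor $p$ disappears from the cost.

Section \ref{sec:prelim} sets up the approximation of complexes by finite ones. Section \ref{sec:lattices} compares the lattices with the de Rham--Witt complex. Section \ref{sec:numerical} bounds the pole orders and degrees that occur, and Section \ref{sec:torsion} bounds the torsion. The algorithms for crystalline cohomology are assembled in Section \ref{sec:computing}. Section \ref{sec:applications} treats the Picard scheme and flat and \'etale cohomology.

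\section{Notation}

Let $k$ be a perfect field of characteristic $p$. Put $W=W(k)$ and $W_N=W/p^N$, and let $\sigma$ be the Frobenius of $W$. A finite field is presented by an irreducible polynomial over $\F_p$, and $\log$ is the binary logarithm. Put $S=W[x_0,\dots,x_r]$ and $\bar S=S/p$. We write $n=\dim X$ and $c=r-n$, and we exclude the trivial cases $n=0$ and $c=0$. Let $f_1,\dots,f_s\in S$ be homogeneous lifts of the equations of $X$, and put
\[
J=(p,f_1,\dots,f_s)\subset S.
\]
The lifts are arbitrary; they need not define a flat scheme over $W$.

A quantity is \emph{moderate in} $e_1,\dots,e_l\ge1$ if it is at most $(\delta e_1\cdots e_l)^{r^{O(1)}}$. It is \emph{moderate} if it is at most $\delta^{r^{O(1)}}$. Such bounds are preserved under a bounded number of substitutions into one another.

Let $\bO=\Omega^\bullet_{S/W}$, graded by $\deg x_l=\deg dx_l=1$. Let $\iota$ be contraction with the Euler vector field, so that $d\iota+\iota d$ is multiplication by the degree. Let $\varphi$ be the $\sigma$-semilinear endomorphism of $\bO$ given by $x_l\mapsto x_l^p$. Then $\varphi(\bO^i)\subset p^i\bO^i$, $\iota\varphi=p\varphi\iota$, and $\varphi(J)\subset J$. For $\kappa\in\{1,p\}$, put $S^{[\kappa]}=W[x_0^\kappa,\dots,x_r^\kappa]$, with the grading inherited from $S$. We write $H^j_+$ for local cohomology with respect to $(x_0^\kappa,\dots,x_r^\kappa)$.

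For a nonempty $I\subset\{0,\dots,r\}$, put $x_I=\prod_{l\in I}x_l$ and $R_I=S[1/x_I]_0$. Let $X_I=X\cap\Spec R_I$, with ideal $J_I\subset R_I$. The complex $\Omega^\bullet_{R_I/W}$ consists of the elements of $\bO[1/x_I]$ of degree zero killed by $\iota$. For a family of complexes $A_I$ with restriction maps, $\Cech(A)$ is the total alternating \v Cech complex. We write $\fib=\cone[-1]$, and $Z^i$ for cocycles of degree $i$. Finally, $\gamma_e(g)=g^e/e!$, and $\gamma_\alpha(g)=\prod_l\gamma_{\alpha_l}(g_l)$ for a multi-index $\alpha$.

\section{Preliminaries on Direct Systems}\label{sec:prelim}

This section explains how to extract the cohomology of an infinite complex from two finite ones, and applies this to \v Cech complexes on $\PP^r$. Only Lemma \ref{lem:lag}, Lemma \ref{lem:cech}, and Proposition \ref{prop:truncation} enter the algorithms.

\subsection{Convergence with Bounded Lag}

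\begin{definition}
A direct system of complexes $(E_t)_{t\ge0}$ is \emph{$B$-null} if $H^*(E_t)\to H^*(E_{t+B})$ is zero for all $t\ge B$. A direct system $(A_t)$ with compatible maps $A_t\to A$ \emph{converges to $A$ with lag $B$} if the system $\cone(A_t\to A)$ is $B$-null.
\end{definition}

\begin{lemma}\label{lem:lag}
\begin{enumerate}
\item If two terms of an exact triangle of direct systems are $B_1$-null and $B_2$-null, then the third is $(B_1+B_2)$-null. Thus lags add under cones and extensions.
\item Suppose that $(A_t)$ converges to $A$ with lag $B$. Then $H^i(A_t)\to H^i(A)$ is surjective for $t\ge2B$. For $t\ge B$, its kernel is the kernel of $H^i(A_t)\to H^i(A_{t+B})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), write the triangle as $E'\to E\to E''$. A class in $H^i(E_t)$ dies in $E''_{t+B_2}$. Its image in $E_{t+B_2}$ therefore comes from $E'_{t+B_2}$, and dies after $B_1$ more steps. For (2), let $E_t$ be the cone. The image of $H^i(A)$ in $H^i(E_t)$ factors through $H^i(E_B)$, so it vanishes for $t\ge2B$. The kernel in question is the image of $H^{i-1}(E_t)$, which dies after $B$ steps.
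\end{proof}

\subsection{Truncated \v Cech Complexes}

\begin{definition}
A graded $S^{[\kappa]}$-module $M$ is \emph{$b$-bounded} if every form of degree at least $b$ in $S^{[\kappa]}$ kills $H^*_+(M)_{\ge b}$.
\end{definition}

This condition is weaker than a bound on the regularity, and it can be verified one point at a time.

\begin{lemma}\label{lem:bounded}
\begin{enumerate}
\item If two terms of a short exact sequence are $b$-bounded, then the third is $(2b+\kappa)$-bounded.
\item If a set of forms of degree at most $b$ in $S^{[\kappa]}$ has no common zero in $\PP^r(\bar k)$, then the ideal it generates contains every form of degree at least $(r+1)b$.
\item Suppose that there is a map $M\to M_0$ or $M_0\to M$ whose kernel and cokernel are killed by a form $h$. If $H^*_+(M_0)_{\ge b}=0$, then $h^2$ kills $H^*_+(M)_{\ge b}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the long exact sequence. For (2), we may assume that $k=\bar k$ and that the forms have the same degree. If this degree is positive, then $r+1$ general linear combinations form a regular sequence modulo $p$. The Hilbert series of a complete intersection and Nakayama's lemma give the claim. In (3), multiplication by $h^2$ on $M$ factors through $M_0$.
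\end{proof}

Let $P_t=\bigoplus_I S^{[\kappa]}x_I^{-\kappa t}$, with the \v Cech differential. Put
\[
C_t(M)=(M\otimes P_t)_0=\bigoplus_I M_{\kappa t|I|}\,x_I^{-\kappa t}.
\]
The direct limit $C_\infty(M)$ is the \v Cech complex of the sheaf associated with $M$.

\begin{lemma}\label{lem:cech}
If $M$ is $b$-bounded, then $(C_t(M))$ converges to $C_\infty(M)$ with lag $(r+1)b$.
\end{lemma}
\begin{proof}
Let $M'$ be the graded \v Cech complex $\bigoplus_I M[x_I^{-\kappa}]$, and put $T_t=(M'\otimes P_t)_0$. The map $S^{[\kappa]}\to P_t$ becomes a homotopy equivalence after inverting any $x_l^\kappa$, since its cone is a Koszul complex. Hence the transition maps of $(T_t)$ are quasi-isomorphisms.

The cone of $M\to M'$ computes $H^*_+(M)$. Therefore $E_t=\cone(C_t(M)\to T_t)$ has a filtration with $r+1$ graded pieces, whose cohomology groups are sums of the groups $H^*_+(M)_{\kappa t|I|}$. On these, the transition from $t$ to $t+b$ is multiplication by $x_I^{\kappa b}$, which vanishes for $t\ge b$. So $(E_t)$ is $(r+1)b$-null. In particular, $C_\infty(M)\to\varinjlim T_t$ is a quasi-isomorphism. Thus $\cone(C_t(M)\to C_\infty(M))$ and $E_t$ have the same cohomology, compatibly with $t$.
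\end{proof}

\begin{definition}
A \emph{lattice complex of level $\kappa$} is a graded subcomplex $\bA\subset\bO[1/p]$ which is an $S^{[\kappa]}$-submodule and satisfies $p^e\bO\subset\bA\subset p^{-e}\bO$ for some $e$. We write $\bA^{i,\iota}$ for the part of $\bA^i\cap\ker\iota$ in degrees divisible by $\kappa$. We write $\bA_I$ for the complex of elements of degree zero in $\bA[x_I^{-\kappa}]\cap\ker\iota$.
\end{definition}

Thus $\Cech(\bA)=\bigoplus_{i=0}^rC_\infty(\bA^{i,\iota})$. For $y=x_I^\kappa$ and $\omega\in\bA$, we have
\[
y^{t+1}d(\omega/y^t)=(t+1)y\,d\omega-t\,d(y\omega)\in\bA.
\]
Hence
\[
\Cech_t(\bA)\coloneqq\bigoplus_{i=0}^rC_{t+i}(\bA^{i,\iota})
\]
is a subcomplex of $\Cech(\bA)$, and its terms are finite free $W$-modules.

\begin{proposition}\label{prop:truncation}
If every $\bA^{i,\iota}$ is $b$-bounded, then $(\Cech_t(\bA)/p^N)$ converges to $\Cech(\bA)/p^N$ with lag $2(r+1)^2b$.
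\end{proposition}
\begin{proof}
Filter by $i$ and apply Lemmas \ref{lem:cech} and \ref{lem:lag}(1). The complexes are $p$-torsion-free, so reduction modulo $p^N$ amounts to taking the cone of $p^N$. This doubles the lag.
\end{proof}

\section{Lattices in the de Rham Complex}\label{sec:lattices}

Here we construct two families of lattice complexes that approximate crystalline cohomology. The first works for all $p$ and carries a Frobenius. The second requires $p$ to be large, and its size does not depend on $p$.

\subsection{The de Rham--Witt Complex}

For a $p$-torsion-free complex $A$ in non-negative degrees and $j\ge0$, put
\[
(\Fil^jA)^i=\begin{cases}p^jA^i&\text{if }i<j,\\ \{\omega\in p^iA^i\mid d\omega\in p^{i+1}A^{i+1}\}&\text{if }i\ge j.\end{cases}
\]
Then $\Fil^0A$ is the d\'ecalage $\eta_pA$ of \cite[\S8]{BO}, and $\Fil^jA=p^jA\cap\Fil^0A$. Division by $p^j$ gives
\begin{equation}\label{eq:gr}
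\Fil^jA/\Fil^{j+1}A\cong\tau_{\le j}(A/p).
\end{equation}
If $A$ vanishes in degrees greater than $r$, then $\Fil^jA=p^jA$ for $j\ge r$.

Let $\cW_I=W\Omega^\bullet(X_I)$. We use the following standard facts \cite[I.3, II.1]{Ill79}, \cite{BLM}.
\begin{itemize}
\item[(W1)] The complex $\cW_I$ is $p$-torsion-free and vanishes in degrees greater than $n$. The projection $\cW_I/p\to\Omega^\bullet(X_I)$ is a quasi-isomorphism. The complex $\Cech(\cW)/p^N$ computes $H^*_\crys(X/W_N)$.
\item[(W2)] The Frobenius $\varphi$ equals $p^iF$ in degree $i$, and it maps $\cW_I$ isomorphically onto $\Fil^0\cW_I$.
\item[(W3)] The operator $F$ induces the inverse Cartier isomorphism $\Omega^i(X_I)\to H^i(\Omega^\bullet(X_I))$.
\end{itemize}
The Nygaard filtration is $\cN^j_I=\varphi^{-1}(\Fil^j\cW_I)$.

The Frobenius lift of $R_I$ defines a homomorphism $R_I\to W(R_I)\to W(\cO(X_I))$, the first arrow having ghost components $\varphi^e$. It extends to a map of differential graded $W$-algebras
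\[
\lambda\colon\Omega^\bullet_{R_I/W}\to\cW_I,
\]
compatible with $\varphi$ and with restriction. It sends $J_I$ into the image of the Verschiebung $V$.

\subsection{Divided Power Lattices}

For an ideal $\mathfrak a=(p,g_1,\dots,g_e)$ of a flat $W$-algebra $R$, put
\[
D_m(\mathfrak a)=\sum_{|\alpha|\le m}R\,\gamma_\alpha(g)\subset R[1/p].
\]
By the binomial formula and the integrality of the numbers $\gamma_l(p)$, this module contains $\gamma_\alpha(h)$ for every tuple $h$ of elements of $\mathfrak a$ and every $|\alpha|\le m$. So it depends only on $\mathfrak a$. Its formation commutes with flat base change. Define
\[
\bK_m=D_m(J)\,\bO.
\]
This is a lattice complex of level $1$, stable under $\iota$ and $\varphi$, with $(\bK_m)_I=D_m(J_I)\Omega^\bullet_{R_I/W}$. Multiplication by $x_l^{\pm p}$ commutes with $d$ modulo $p$. Hence $\Fil^j\bK_m$ is a lattice complex of level $p$, and $(\Fil^j\bK_m)_I=\Fil^j((\bK_m)_I)$.

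For $e\ge1$, the element $\gamma_e(Vw)=(p^{e-1}/e!)V(w^e)$ lies in the image of $V$. Therefore $\lambda$ extends to $(\bK_m)_I\to\cW_I$. The next statement is a quantitative form of the crystalline Poincar\'e lemma.

\begin{lemma}\label{lem:poincare}
The system $((\bK_m)_I/p)_m$ converges to $\cW_I/p$ with lag $B=r(p+1)$.
\end{lemma}
\begin{proof}
Write $R=R_I$ and $\bar R=R/p$. The composite $(\bK_m)_I/p\to\Omega^\bullet(X_I)$ is surjective, and it kills the multiples of $\gamma_\alpha(g)$ for $g$ in $J_I$ and $\alpha\ne0$. Let $G_m$ be its kernel. By (W1), it suffices to show that $H^*(G_m)\to H^*(G_{m+B})$ is zero. These are modules over the subring $\bar R^p$ of $p$-th powers, so the question is local on $\Spec\bar R$.

Away from $X$, we have $D_m=\frac1{m!}R$. The transition map is then zero modulo $p$, because $B\ge p$.

Near a point of $X$, choose an \'etale map $R_0=W[z_1,\dots,z_c,y_1,\dots,y_n]\to R$ such that the ideal of $X$ is $(p,z)$. Then $\bar R=\bar R_0\otimes_{\bar R_0^p}\bar R^p$. So $G_m$ arises from the analogous complex for $R_0$ by the flat base change $\bar R_0^p\to\bar R^p$, and we may assume that $R=R_0$. In this case
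\[
D_m=\bigoplus_\beta p^{-v_m(\beta)}z^\beta W[y],\qquad v_m(\beta)=\max\{v_p(\alpha!)\mid\alpha\le\beta,\ |\alpha|\le m\}.
\]
Grade $D_m\Omega^\bullet_{R/W}$ by the multidegree in $z$, counting $dz_l$ like $z_l$. Writing $1_T$ for the indicator vector of $T$, the component of multidegree $\beta$ is
\[
K_m^{(\beta)}=\bigoplus_{T\subset\operatorname{supp}\beta}p^{-v_m(\beta-1_T)}z^{\beta-1_T}dz_T\wedge\Omega^\bullet_{W[y]/W}.
\]
We have $G_m=\bigoplus_{\beta\ne0}K_m^{(\beta)}/p$, and we distinguish two cases.

Suppose that $0<|\beta|\le m+B$. Then $K^{(\beta)}_{m+B}$ is the tensor product of $\Omega^\bullet_{W[y]/W}$ with the contractible complexes $W\gamma_{\beta_l}(z_l)\to W\gamma_{\beta_l-1}(z_l)dz_l$ for $l\in\operatorname{supp}\beta$. So it is acyclic modulo $p$.

Suppose that $|\beta|>m+B$, and put $\beta'=\beta-1_T$. If $\alpha\le\beta'$ and $|\alpha|\le m$, then $|\beta'-\alpha|>rp$. So we can add $p$ to some coordinate of $\alpha$ while keeping $\alpha\le\beta'$, and this increases $v_p(\alpha!)$. Hence $v_{m+B}(\beta')>v_m(\beta')$, which means that $K_m^{(\beta)}\subset pK^{(\beta)}_{m+B}$.
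\end{proof}

\begin{proposition}\label{prop:convergence}
For $0\le j\le r$, the systems $(\Cech(\bK_m)/p^N)_m$ and $(\Cech(\Fil^j\bK_m)/p^N)_m$ converge to $\Cech(\cW)/p^N$ and $\Cech(\Fil^j\cW)/p^N$, respectively, with lag
\[
r(r+1)(p+1)(N+4r).
\]
\end{proposition}
\begin{proof}
Let $B$ be as in Lemma \ref{lem:poincare}. The $p$-adic filtration shows that $(\bK_m)_I/p^N$ converges with lag $NB$. The kernels and cokernels of the maps $H^e((\bK_m)_I/p)\to H^e(\cW_I/p)$ die after $B$ steps, so every truncation $\tau_{\le i}((\bK_m)_I/p)$ converges with lag $2B$. By \eqref{eq:gr}, the complex $\Fil^j(\bK_m)_I$ is a successive extension of $p^r(\bK_m)_I$ and at most $r$ such truncations. Taking the cone of $p^N$ gives the lag $(N+4r)B$. Forming the \v Cech complex multiplies the lag by $r+1$.
\end{proof}

\subsection{Large Characteristic}

Put $J^e=S$ for $e\le0$, and define a lattice complex of level $1$ by
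\[
\bF^m=\bigoplus_iJ^{m-i}\bO^i.
\]
Since $\varphi\lambda(J_I)\subset p\cW_I$, we have $\lambda(\bF^m_I)\subset\cN^m_I$. The following lemma is a version of the comparison between the divided power and Nygaard filtrations below $p$, which goes back to \cite[\S8]{BO} and \cite{FM}.

\begin{lemma}\label{lem:nygaard}
If $m\le p$, then $\lambda\colon\bF^0_I/\bF^m_I\to\cW_I/\cN^m_I$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
By \eqref{eq:gr}, (W1), and (W2), it suffices to show that $p^{-e}\varphi\lambda$ induces a quasi-isomorphism
\[
\theta\colon\bF^e_I/\bF^{e+1}_I\to\tau_{\le e}\Omega^\bullet(X_I)
\]
for $e<p$. This is a map of complexes of $\cO(X_I)$-modules, with $\cO(X_I)$ acting on the target through Frobenius. So we may localize and use coordinates $z,y\in R_I$ as in Lemma \ref{lem:poincare}. In degree $i\le e$, the source is free on the elements
\[
p^{e-i-|\alpha|}z^\alpha dz_T\wedge dy_{T'},\qquad|\alpha|\le e-i,\quad|T|+|T'|=i.
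\]
The differential differentiates $z^\alpha$ only, and it preserves $w=|\alpha|+|T|\le e<p$. Contraction with $\sum z_l\partial/\partial z_l$ is a homotopy from $w$ to zero. Thus the cohomology is free on the elements $p^{e-i}dy_{T'}$. By (W3), the map $\theta$ sends them to the inverse Cartier images of the $dy_{T'}$, which form a basis of the cohomology of the target.
\end{proof}

Put $L_m=\cone(\Cech(\bF^m)\to\Cech(\bF^0))/p^N$.

\begin{proposition}\label{prop:large}
If $p\ge r+2N$, then
\[
H^i_\crys(X/W_N)\cong\im\bigl(H^i(L_{r+2N})\to H^i(L_{r+N})\bigr).
\]
\end{proposition}
\begin{proof}
For $m\ge r$, we have $\cN^{m+N}=p^N\cN^m$. So the maps $\cN^{r+2N}\to\cN^{r+N}$ and $\cN^{r+N}\to\cW$ vanish modulo $p^N$. By Lemma \ref{lem:nygaard}, we obtain exact sequences
\[
0\to H^i_\crys(X/W_N)\to H^i(L_m)\to H^{i+1}(\Cech(\cN^m)/p^N)\to0
\]
for $m=r+N$ and $m=r+2N$. The map between them is the identity on the left and zero on the right.
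\end{proof}

\section{Numerical Conditions}\label{sec:numerical}

We now establish the two degree bounds used later. The first controls the pole order in the \v Cech complexes. The second controls the degree of the hypersurface sections in Section \ref{sec:torsion}. Both can be checked after the faithfully flat extension $W\to W(\bar k)$, so in this section $k$ is algebraically closed.

\subsection{Comparison with Complete Intersections}

\begin{lemma}\label{lem:chart}
For each closed point $x\in X$, there are forms $g_1,\dots,g_c\in J$ of degree $\delta$, linear forms $y_0,\dots,y_n\in S$, and a form $h\in S$ of degree $c(\delta-1)$ with the following properties.
\begin{enumerate}
\item The ring $S$ is finite free over the polynomial ring $S_0=W[g,y]$.
\item The Jacobian determinant $\Delta$ of $(g,y)$ does not vanish at $x$.
\item We have $h(x)\ne0$ and $hJ\subset(p,g)$.
\end{enumerate}
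\end{lemma}
\begin{proof}
It suffices to construct the forms modulo $p$ and lift them. The forms of degree $\delta$ in $J$ generate the ideal sheaf of $X$. Hence $c$ general ones define a complete intersection $X'\subset\PP^r_k$ that contains $X$ and coincides with it near $x$. General linear forms then give (1) and (2).

Let $\mathscr A\subset\cO_{X'}$ be the annihilator of the ideal of $X$. Duality gives $\omega_X=\mathscr A\otimes\omega_{X'}$, and $\omega_{X'}=\cO_{X'}(c\delta-r-1)$. Therefore $\mathscr A(c(\delta-1))\cong\omega_X(n+1)$. This sheaf is a quotient of $\Omega^n_{\PP^r}(n+1)$, so it is globally generated. Choose a section generating it at $x$. Since $n>0$, we have $\bigoplus_vH^0(\cO_{X'}(v))=\bar S/(g)$, so this section is given by a form $h$. It satisfies (3).
\end{proof}

\subsection{Bounds for the Lattices}

\begin{lemma}\label{lem:modules}
The $S$-modules $D_m(J)$ and $J^m$ are $b$-bounded with $b$ moderate in $m+1$. The $S^{[p]}$-modules $Z^i(\bK_m/p)$ are $b$-bounded with $b$ moderate in $m+1$ and $p$.
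\end{lemma}
\begin{proof}
By Lemma \ref{lem:bounded}(2) and (3), it suffices to do the following for each closed point $x\in\PP^r_k$. We must compare our module with a model whose local cohomology vanishes above a moderate degree. The comparison map must have kernel and cokernel killed by a form of moderate degree that is nonzero at $x$.

Suppose first that $x\in X$, and use the notation of Lemma \ref{lem:chart}. Put $J_0=(p,g)\subset S_0$ and $K_0=D_m(J_0)\Omega^\bullet_{S_0/W}$. Consider the $S_0$-modules $D_m(J_0)$ and $J_0^m$, for which we put $\kappa=1$, and the $\bar S_0^p$-modules $Z^i(K_0/p)$, for which we put $\kappa=p$. They are multigraded by the exponents of the variables $g,y$, counting each differential like its variable. Multiplication by the $\kappa$-th power of a variable is bijective on the components in which the exponent of that variable exceeds $m$. So their Koszul homology is concentrated in multidegrees with all exponents at most $m+\kappa$. Their minimal free resolutions are thus generated in degrees at most
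\[
b_0=(r+1)(m+\kappa)\delta.
\]
Our models are their base changes along the flat maps $S_0\to S$ and $\bar S_0^p\to\bar S^p$. The local cohomology of these vanishes in degrees at least $b_0$.

Since $hJ\subset J_0S\subset J$, the inclusions $D_m(J_0S)\subset D_m(J)$ and $J_0^mS\subset J^m$ have cokernels killed by $h^m$. This settles the first two modules at $x$. For the third, consider the maps of complexes of $\bar S^p$-modules
\begin{equation}\label{eq:compare}
(K_0/p)\otimes_{\bar S_0^p}\bar S^p\longrightarrow(D_m(J_0S)\bO)/p\longrightarrow\bK_m/p.
\end{equation}
The kernel and cokernel of the second are killed by $h^{pm}$. In degree $i$, the first is obtained by tensoring $D_m(J_0)$ over $S_0$ with
\[
\psi_i\colon\Omega^i_{\bar S_0/k}\otimes_{\bar S_0^p}\bar S^p\to\Omega^i_{\bar S/k}.
\]
This is a map of free graded $\bar S^p$-modules of the same rank, which is at most $(2p)^{r+1}$. Their generators have degrees between $0$ and $(r+1)p\delta$. The map is bijective where $\bar S_0\to\bar S$ is \'etale, that is, where $\Delta\ne0$. So $\det\psi_i$ is nonzero at $x$, and its degree is moderate in $p$. The adjugate $(\det\psi_i)\psi_i^{-1}$ is $\bar S_0$-linear. Hence $\prod_i\det\psi_i$ kills the kernel and cokernel of the first map in \eqref{eq:compare}.

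If an element of $\bar S^p$ kills the kernel and cokernel of a map of complexes, then its square kills the kernel and cokernel of the induced map on cocycles. This settles $Z^i(\bK_m/p)$ at $x$.

Now suppose that $x\notin X$, and choose $l$ with $f_l(x)\ne0$. The inclusions $J^m\subset S$, $D_m(J)\subset\frac1{m!}S$, and $\bK_m\subset\frac1{m!}\bO$ have cokernels killed by $f_l^m$. We may therefore use the models $S$ and $Z^i(\bO/p)$. The multigraded argument above applies to them with the variables $x_0,\dots,x_r$.
\end{proof}

\begin{proposition}\label{prop:poles}
Let $\bA$ be $\bK_m$, $\bF^m$, or $\Fil^j\bK_m$, and let $\kappa$ be its level. Then $(\Cech_t(\bA)/p^N)_t$ converges to $\Cech(\bA)/p^N$ with a lag that is moderate in $m+1$ and $\kappa$.
\end{proposition}
\begin{proof}
Each $\bA^i$ is either a sum of shifted copies of $D_m(J)$ or of $J^{m-i}$, or an extension of $Z^i(\bK_m/p)$ by $p\bK_m^i$. So it is $b$-bounded for some $b$ of the required size.

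On the part of $\bA^i$ in degrees divisible by $\kappa$, define the $S^{[\kappa]}$-linear map
\begin{equation}\label{eq:retraction}
\rho_l(\omega)=\iota(x_l^{\kappa-1}dx_l\wedge\omega).
\end{equation}
It takes values in $\bA^{i,\iota}$. This is clear except when $\bA=\Fil^j\bK_m$ and $i\ge j$. In that case, the form $\theta=x_l^{p-1}dx_l\wedge\omega$ has degree divisible by $p$, so $d\iota\theta=(\deg\theta)\theta-\iota d\theta$ lies in $p^{i+1}\bK_m$. On $\bA^{i,\iota}$, the map $\rho_l$ is multiplication by $x_l^\kappa$. Thus multiplication by $x_l^\kappa$ on $\bA^{i,\iota}$ factors through a direct summand of $\bA^i$. Hence $\bA^{i,\iota}$ is $(b+\kappa)$-bounded, and Proposition \ref{prop:truncation} applies.
\end{proof}

\subsection{A Vanishing Theorem}

Kodaira vanishing can fail in characteristic $p$, so we need a substitute. We deduce it from annihilators of cohomology, in the spirit of \cite{NS}.

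\begin{proposition}\label{prop:vanishing}
There is a moderate $u_0$ such that $H^j(X,\Omega^i_X(-u))=0$ for all $i$, all $j<n$, and all $u\ge u_0$.
\end{proposition}
\begin{proof}
Put $E=\Omega^i_X$ with $0\le i\le n$, and write $H^j_*(E)=\bigoplus_vH^j(E(v))$. We first show that, for some moderate $b$, all forms of degree at least $b$ kill $H^j_*(E)$ for $0<j<n$.

Let $\tilde E$ be the vector bundle on $X$ associated with the graded module $\Omega^i_{(S/J)/k}$, so that $E=\ker\iota\subset\tilde E$. Fix $x\in X$ with $x_l(x)\ne0$, and apply Lemma \ref{lem:chart}. By \eqref{eq:retraction}, multiplication by $x_l$ on $E$ factors through $\tilde E$. The forms $dy_T$ span a subsheaf of $\tilde E$ isomorphic to a sum of copies of $\cO_X(-i)$. By Cramer's rule, multiplication by $\Delta^i$ factors through this subsheaf. Multiplication by $h$ on $\cO_X$ factors through the structure sheaf of the complete intersection $X'$, for which $H^j_*$ vanishes. Hence $x_l\Delta^ih$ kills $H^j_*(E)$. The equations of $X$ also kill it, so Lemma \ref{lem:bounded}(2) provides $b$.

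Put $Y_0=X$. For $0<e<n$, let $Y_e$ be a smooth section of $Y_{e-1}$ by a form of degree $2^{e-1}b$. By the restriction sequences and induction, forms of degree at least $2^eb$ kill $H^j_*(E|_{Y_e})$ for $0<j<n-e$. Consequently, the connecting maps
\[
H^{j-1}\bigl(E|_{Y_e}(v+2^{e-1}b)\bigr)\to H^j\bigl(E|_{Y_{e-1}}(v)\bigr)
\]
are surjective for $0<j\le n-e$. For $j<n$, the group $H^j(E(-u))$ is thus a quotient of $H^0(E|_{Y_j}((2^j-1)b-u))$.

Finally, $E^\vee=\Omega_X^{n-i}\otimes\omega_X^{-1}$. The sheaf $\Omega_X^{n-i}(n-i+1)$ is globally generated. So is $\omega_X^{-1}(c\delta-r-1)$, which is the determinant of the conormal bundle twisted by $\delta$. Therefore $E$ is a subbundle of a sum of copies of $\cO_X(c\delta)$. As $\dim Y_j>0$, we may take $u_0=2^nb+c\delta$.
\end{proof}

\section{Bounding the Torsion}\label{sec:torsion}

In this section $k=\F_q$ with $q=p^a$. We prove Theorem \ref{thm:torsion} by induction on the dimension. Each hypersurface section gives an integer polynomial in Frobenius that kills the new torsion, and a resultant of such polynomials gives an integer that kills it.

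Fix $u\ge2$. We call a smooth geometrically connected $X\subset\PP^r$ of dimension $n\ge1$ \emph{$u$-good} if it is cut out by forms of degree at most $u$ and
\[
H^j(X,\Omega^i_X(-lu))=0\qquad\text{for all }i+j<n\text{ and }l\ge1.
\]
Write $H^i(X)=H^i_\crys(X/W)$. Let $\varepsilon(X)$ be the least $e\ge0$ such that $p^e$ kills the torsion of $H^*(X)$. It is unchanged by extension of $k$.

\subsection{Hypersurface Sections}

Let $X$ be $u$-good with $n\ge2$. Let $Y$ be a smooth section of $X$ by a form of degree $u$, defined over $k$, and put $\Phi=\varphi^a$. Define
\[
Q_Y(T)=\frac{\det(T-\Phi\mid H^{n-1}(Y)[1/p])}{\det(T-\Phi\mid H^{n-1}(X)[1/p])}.
\]
By Katz and Messing \cite{KM}, these determinants agree with their $\ell$-adic counterparts. So $Q_Y$ is a monic polynomial in $\Z[T]$ whose roots have absolute value $q^{(n-1)/2}$ \cite{WeilI}. The next lemma includes Berthelot's weak Lefschetz theorem \cite{Ber73}. We give the proof to keep track of $u$.

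\begin{lemma}\label{lem:lefschetz}
The variety $Y$ is $u$-good, and $H^i(X)\to H^i(Y)$ is injective for $i<n$. Moreover, $p^{\varepsilon(Y)}Q_Y(\Phi)$ kills the torsion of $H^n(X)$.
\end{lemma}
\begin{proof}
The restriction sequence gives $H^j(\Omega^i_X|_Y(-lu))=0$ for $i+j<n-1$. Induction on $i$, using
\[
0\to\Omega^{i-1}_Y(-u)\to\Omega^i_X|_Y\to\Omega^i_Y\to0,
\]
shows that $Y$ is $u$-good. The kernel of $\Omega^i_X\to\Omega^i_Y$ is an extension of $\Omega^{i-1}_Y(-u)$ by $\Omega^i_X(-u)$, so its $H^j$ vanishes for $i+j<n$.

Let $P=\fib(R\Gamma_\crys(X/W)\to R\Gamma_\crys(Y/W))$, a perfect complex. Since crystalline cohomology reduces to de Rham cohomology modulo $p$, we have shown that $H^i(P\otimes^Lk)=0$ for $i<n$. Hence $H^i(P)=0$ for $i<n$, and $H^n(P)$ is torsion-free. This gives the injectivity and an exact sequence
\[
0\to H^{n-1}(X)\to H^{n-1}(Y)\to H^n(P)\to H^n(X)\to H^n(Y).
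\]
Let $M\subset H^n(P)$ be the preimage of the torsion of $H^n(X)$. It is torsion-free, and $\Phi$ acts on $M[1/p]$ with characteristic polynomial $Q_Y$. Thus $Q_Y(\Phi)M=0$. If $x\in H^n(X)$ is torsion, then $p^{\varepsilon(Y)}x$ vanishes on $Y$, so it lies in the image of $M$.
\end{proof}

\subsection{An Effective gcd Theorem}

\begin{lemma}\label{lem:reflections}
Let $V$ be a finite-dimensional vector space with a nondegenerate symmetric or alternating form. Let $\Sigma\subset V\setminus\{0\}$ be nonempty. For each $v\in\Sigma$, let $s_v(w)=w+c_v(w,v)v$ be an automorphism with $c_v\ne0$. Assume that the group $G$ generated by the $s_v$ preserves $\Sigma$ and acts irreducibly. Then for every $\gamma\in\mathrm{GL}(V)$ and every scalar $\xi$, there is a $g\in G$ such that $\gamma g-\xi$ is invertible.
\end{lemma}
\begin{proof}
By irreducibility, $\Sigma$ spans $V$. If $H$ is a proper subspace, then $\Sigma\setminus H$ also spans $V$. Indeed, its span is nonzero. It is stable under $s_v$ for $v\notin H$, because it contains $v$. It is stable under $s_v$ for $v\in H$, because then $s_v$ preserves $\Sigma\setminus H$.

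It follows that $\Sigma$ is not contained in a union $H_1\cup H_2$ of two proper subspaces. Otherwise, we could choose $v_1\in\Sigma\setminus H_2$ and $v_2\in\Sigma\setminus H_1$ with $(v_2,v_1)\ne0$. Then $s_{v_1}(v_2)\in\Sigma$ would lie in neither subspace.

Choose $g$ so that the kernel of $A=\gamma g-\xi$ has minimal dimension. If this kernel is nonzero, there is a $v\in\Sigma$ with $v\notin(\ker A)^\perp$ and $\gamma gv\notin\im A$. We have
\[
(\gamma gs_v-\xi)w=Aw+c_v(w,v)\gamma gv.
\]
So the kernel of $\gamma gs_v-\xi$ is $\ker A\cap v^\perp$, which contradicts minimality.
\end{proof}

We use the following bound of Katz \cite{Katz}. If a closed subscheme of $\mathbb A^e_{\bar k}$ is defined by $\nu$ equations of degree at most $D$, then the sum of its compactly supported $\ell$-adic Betti numbers is at most
\begin{equation}\label{eq:katz}
6\cdot2^\nu(\nu D+3)^{e+1}.
\end{equation}
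The last step of the next proof is modeled on Deligne's method for recovering a local system from its Frobenius traces over small fields \cite{Del12}.

\begin{proposition}\label{prop:gcd}
Let $X$ be $u$-good with $n\ge2$. There is an extension $k'/k$ of degree at most $u^{r^{O(1)}}$ with the following property. As $Y$ ranges over the smooth sections of $X_{k'}$ of degree $u$, the polynomials $Q_Y$, formed over $k'$, have no common root.
\end{proposition}
\begin{proof}
\emph{The family.} Let $\mathbb A^M$ be the space of forms of degree $u$, where $M=\binom{u+r}r$. Consider the pairs consisting of a point of $X$ and a form whose restriction to $X$ vanishes there to order at least two. On each standard chart of $\PP^r$, the Jacobian criterion defines this set by equations of degree at most $D=(r+1)(u+1)$. By the B\'ezout inequality \cite{Heintz}, the sum of the degrees of the components of its image in $\mathbb A^M$ is at most $(r+1)D^{r+M}$. This image is closed and defined over $k$, and it is not all of $\mathbb A^M$ by Bertini's theorem. So it lies in a hypersurface over $k$ of at most that degree. Let $U$ be the complement, and let $\pi\colon\mathcal Y\to U$ be the smooth family of sections.

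The lisse sheaf $\mathcal V=R^{n-1}\pi_*\Ql/H^{n-1}(X_{\bar k},\Ql)$ is pure of weight $n-1$. The characteristic polynomial of the Frobenius $F_t$ at $t\in U(k')$ is $Q_{Y_t}$. Each geometric fiber is set-theoretically cut out by $r+1$ forms of degree $u$. So \eqref{eq:katz} shows that the rank $b$ of $\mathcal V$ is at most $u^{r^{O(1)}}$. We may assume that $b>0$.

By the hard Lefschetz theorem, a stalk $V$ of $\mathcal V$ is identified with the span of the vanishing cycles, on which the intersection form is nondegenerate \cite[4.3.9]{WeilII}. Since $u\ge2$, a generic pencil is a Lefschetz pencil. Its vanishing cycles are conjugate up to sign, also when $p=2$ \cite[\S4.2]{WeilII}. Hence the Picard--Lefschetz transformations act irreducibly on $V$, as in \cite[5.5]{WeilI}. Thus the geometric monodromy group of $\mathcal V$ contains a group $G$ as in Lemma \ref{lem:reflections}.

\emph{Betti numbers.} Let $\mathcal V_0$ be a constant twist of $\mathcal V$ of weight zero. Put
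\[
\mathcal E=\bigoplus_{i=0}^b{\textstyle\bigwedge^i}\mathcal V_0,\qquad\beta=\dim H^*_c(U_{\bar k},\mathcal E\otimes\mathcal E^\vee).
\]
Geometrically, $\mathcal V$ is self-dual and a direct summand of $R^{n-1}\pi_*\Ql$. So each of the $(b+1)^2$ summands of $\mathcal E\otimes\mathcal E^\vee$ is a direct summand of a higher direct image of $\Ql$ from a fiber power $\mathcal Y^l\to U$ with $l\le2b$. The total direct image is the sum of its shifted cohomology sheaves, by hard Lefschetz and \cite{Del68}. Therefore
\[
\beta\le(b+1)^2\max_{l\le2b}\dim H^*_c(\mathcal Y^l_{\bar k},\Ql).
\]
Decomposing $\PP^r$ into affine cells splits $\mathcal Y^l$ into $(r+1)^l$ affine pieces. For each piece, the number of variables, the number of equations, and the logarithms of their degrees are at most $u^{r^{O(1)}}$. By \eqref{eq:katz}, we get $\log\beta\le u^{r^{O(1)}}$. So we can choose $k'$ of the required degree such that $q'=\#k'>\beta^2$.

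\emph{Characters.} Let $\mathfrak F\subset\pi_1(U_{k'})$ be the coset of the geometric fundamental group that lies over the geometric Frobenius. Suppose that $\xi$ is a root of $Q_{Y_t}$ for all $t\in U(k')$. The function $\chi(w)=\det(\xi-w\mid V)$ on $\mathfrak F$ is a linear combination of the characters of the irreducible constituents of $\mathcal E$ on $U_{k'}$.

An element of $\mathfrak F$ cyclically permutes the geometric isotypic components of such a constituent. If there are several components, the character vanishes on $\mathfrak F$. If there is only one, the constituent is geometrically irreducible, because the Galois group of $k'$ is procyclic. Two geometrically irreducible constituents that are geometrically isomorphic have proportional characters on $\mathfrak F$. Hence $\chi=\sum_ic_i\chi_i$ on $\mathfrak F$, where the $\chi_i$ are the characters of constituents $\rho_i$ that are geometrically irreducible and pairwise geometrically non-isomorphic.

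Identify $\Ql$ with $\mathbb C$, and put $\beta_{ij}=\dim H^*_c(U_{\bar k},\rho_i\otimes\rho_j^\vee)$. The trace formula and \cite[3.3.1]{WeilII} give
\[
\Bigl|\,q'^{-M}\sum_{t\in U(k')}\chi_i(F_t)\overline{\chi_j(F_t)}-\mathbf 1_{i=j}\Bigr|\le\beta_{ij}\,q'^{-1/2}.
\]
Since $\mathcal E$ is geometrically semisimple, $\sum_{i,j}\beta_{ij}\le\beta<q'^{1/2}$. So the Gram matrix of the functions $t\mapsto\chi_i(F_t)$ is invertible. As $\chi(F_t)=0$ for all $t$, every $c_i$ is zero. Then $\chi$ vanishes on all of $\mathfrak F$, contradicting Lemma \ref{lem:reflections}.
\end{proof}

\subsection{The Bound}

\MainTorsion
\begin{proof}
By Proposition \ref{prop:vanishing}, the variety $X$ is $u$-good for some moderate $u$. We keep this $u$ fixed during the induction. The cohomology of a curve is torsion-free, so suppose that $n\ge2$. Extend scalars to the field $k'$ of Proposition \ref{prop:gcd}, of order $q'$.

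Let $b$ be the common degree of the polynomials $Q_Y$. If $b=0$, put $\varrho=1$. Otherwise, let $Q_0$ be one of them, and choose others $Q_1,\dots,Q_b$ such that each root of $Q_0$ is missed by some $Q_i$. Each root of $Q_0$ is a root of $Q=\sum_{i=1}^be^iQ_i$ for at most $b$ values of $e$. So there is an integer $1\le e\le b^2+1$ for which $Q$ and $Q_0$ are coprime. Their resultant $\varrho$ is a nonzero integer in the ideal $(Q_0,\dots,Q_b)\subset\Z[T]$, and
\[
|\varrho|\le\bigl(b(b^2+1)^b(2q'^{\,n})^b\bigr)^b.
\]
Thus $v_p(\varrho)\le a\,u^{r^{O(1)}}$.

Let $\varepsilon'$ be the maximum of $\varepsilon(Y)$ over the smooth sections of degree $u$ defined over $k'$. By Lemma \ref{lem:lefschetz}, the integer $p^{\varepsilon'}\varrho$ kills the torsion of $H^i(X)$ for $i\le n$. By Poincar\'e duality \cite{Ber74}, the torsion of $H^i(X)$ is dual to that of $H^{2n+1-i}(X)$. Hence
\[
\varepsilon(X)\le\varepsilon'+a\,u^{r^{O(1)}}.
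\]
The sections $Y$ are $u$-good. The induction has fewer than $r$ steps, and each multiplies $a$ by at most $u^{r^{O(1)}}$. Therefore $\varepsilon(X)\le a\,u^{r^{O(1)}}\le a\,\delta^{r^{O(1)}}$.
\end{proof}

\section{Computing \texorpdfstring{$H^i_\crys(X/W)$}{Crystalline Cohomology}}\label{sec:computing}

We now turn the preceding estimates into linear algebra. We first work modulo $p^N$, and then take $N$ larger than the exponent of the torsion. Until the last subsection, $k=\F_q$.

\subsection{Finite Precision}

Arithmetic in $W_e$, including $\sigma$, takes time polynomial in $e\log q$. Smith normal forms over $W_e$ are found by pivoting on an entry of least valuation. So kernels, images, and cohomology of matrices over $W_e$ take polynomial time.

\begin{lemma}\label{lem:matrices}
Let $\bA$ be $\bK_m$, $\bF^m$, or $\Fil^j\bK_m$ with $j\le r$, and let $\kappa$ be its level. The complexes $\Cech_t(\bA)/p^N$, and the maps between them induced by inclusions, are computable in time moderate in $m+1$, $t+1$, $\kappa$, $N$, and $\log q$. If $p$ is added to this list, the same holds for the reductions of
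\[
\varphi\colon\Cech_t(\bK_m)\to\Cech_{p(t+r)}(\bK_m),\qquad p^{-j}\varphi\colon\Cech_t(\Fil^j\bK_m)\to\Cech_{p(t+r)}(\Fil^0\bK_m).
\]
\end{lemma}
\begin{proof}
Only graded pieces of $\bO$ of moderate degree occur, and they have moderate rank. We compute the graded pieces of $D_m(J)$ by the recursion
\[
D_m(p,f_1,\dots,f_l)=\sum_{e=0}^m\gamma_e(f_l)\,D_{m-e}(p,f_1,\dots,f_{l-1}),
\]
storing a basis for each degree and each pair $(m,l)$. The same applies to $J^m=J\cdot J^{m-1}$. The conditions defining $\Fil^j$ are linear congruences, and $\ker\iota$ is a direct summand of each graded piece of $\bO$, defined over $\Z$. All the lattices lie between $p^e\bO$ and $p^{-e}\bO$ with $e=m+r+1$. Therefore precision $N+O(e)$ suffices to choose bases and to find the matrices modulo $p^N$.
\end{proof}

The two approximations are combined as follows.

\begin{lemma}\label{lem:two}
Let $(A_{m,t})$ be a direct system of complexes in two indices, mapping compatibly to a system $(A_m)$. Suppose that $(A_m)$ converges to $A$ with lag $B$, and that $(A_{m,t})_t$ converges to $A_m$ with lag $B'$ for $m=2B$ and $m=3B$. Then $H^i(A_{2B,2B'})\to H^i(A)$ is surjective. For $t\ge B'$, a class in $H^i(A_{2B,t})$ vanishes in $H^i(A)$ if and only if it vanishes in $H^i(A_{3B,t+B'})$. In particular,
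\[
H^i(A)\cong\im\bigl(H^i(A_{2B,2B'})\to H^i(A_{3B,3B'})\bigr).
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:lag}(2) to each index in turn.
\end{proof}

\begin{proposition}\label{prop:finite}
The module $H^i_\crys(X/W_N)$ is computable in time moderate in $N$ and $\log q$. Together with its Frobenius and the reduction maps to lower precision, it is computable in time moderate in $N$, $p$, and $\log q$.
\end{proposition}
\begin{proof}
We begin with the second statement. Apply Lemma \ref{lem:two} to $A_{m,t}=\Cech_t(\bK_m)/p^N$. By Propositions \ref{prop:convergence} and \ref{prop:poles}, the lags $B$ and $B'$ are moderate in $N$ and $p$. We obtain generators of $H^i_\crys(X/W_N)$ as cocycles in $A_{2B,2B'}$, together with their relations. Frobenius sends these cocycles into $A_{2B,t}$ with $t=p(2B'+r)$. We express the results in terms of the generators by solving linear equations in $H^i(A_{3B,t+B'})$. The same lags are valid at lower precision, which gives the reduction maps.

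If $p<r+2N$, the first statement follows from the second. If $p\ge r+2N$, use Proposition \ref{prop:large}. The complexes $\bF^m$ have level $1$. So the systems $\cone(\Cech_t(\bF^m)\to\Cech_t(\bF^0))/p^N$, for $m=r+N$ and $m=r+2N$, converge to $L_m$ with a common lag that is moderate in $N$ alone. Lemmas \ref{lem:lag}(2) and \ref{lem:matrices} then compute $H^i(L_{r+2N})\to H^i(L_{r+N})$ and its image.
\end{proof}

\subsection{Integral Cohomology}

Write $H^i_\crys(X/W)\cong W^{b_i}\oplus T_i$, where $T_i$ is torsion. A perfect complex over $W$ is the sum of its shifted cohomology modules. Hence
\begin{equation}\label{eq:uct}
H^i_\crys(X/W_N)\cong W_N^{b_i}\oplus T_i/p^N\oplus T_{i+1}[p^N].
\end{equation}
We can now prove the first main result.

\MainCrys
\begin{proof}
Let $\varepsilon$ be the effective bound of Theorem \ref{thm:torsion}, and put $N=\varepsilon+1$. This is moderate in $\log q$, so Proposition \ref{prop:finite} computes the left side of \eqref{eq:uct} in the stated time. The number of its cyclic summands of length $N$ is $b_i$. The shorter summands form $T_i\oplus T_{i+1}$. Starting from $T_0=0$, we determine the $T_i$ one after another.
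\end{proof}

\MainFrob
\begin{proof}
The reduction map $H^i_\crys(X/W_{N+\varepsilon})\to H^i_\crys(X/W_N)$ is multiplication by $p^\varepsilon$ on the last summand of \eqref{eq:uct}, so it is zero there. Its image is therefore $H^i_\crys(X/W)/p^N$. Apply Proposition \ref{prop:finite}.
\end{proof}

\subsection{Finitely Generated Fields}

Let $k_0$ be a finitely generated field of characteristic $p$, explicitly presented as in \cite[\S2]{KV}, and let $k$ be its perfect closure. Elements of $k$ are represented as $p$-power roots of elements of $k_0$. Arithmetic, valuations, and division in $W_e(k)$ are then computable in Witt coordinates.

\begin{theorem}\label{thm:general}
Let $X$ be smooth, projective, and geometrically connected over $k_0$. There is an algorithm that computes the $W$-modules $H^i_\crys(X_k/W)$, and their Frobenius endomorphisms to any given precision.
\end{theorem}
\begin{proof}
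Proposition \ref{prop:finite} holds over $k$ without the time bound. We next find the ranks $b_i$. A monic Gr\"obner basis of the ideal of $X$ defines a flat projective model over the subring of $k_0$ generated by its coefficients. Search through the closed points of this ring until the fiber is smooth. The ranks of crystalline cohomology are the $\ell$-adic Betti numbers \cite{KM, Ill94}, which are constant in smooth proper families. So Theorem \ref{thm:crys}, applied to this fiber, gives the $b_i$.

Now increase $N$ until $H^i_\crys(X_k/W_N)$ has exactly $b_i$ cyclic summands of length $N$ for every $i$. By \eqref{eq:uct}, this happens precisely when $p^{N-1}$ kills all the torsion. We conclude as in the two preceding proofs.
\end{proof}

\section{Applications}\label{sec:applications}

We return to the invariants considered in \cite{KV}. The first application uses only the module structure of crystalline cohomology. The others use Frobenius.

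\subsection{Betti Numbers and the Picard Scheme}

\MainBetti
\begin{proof}
By \cite{KM}, the Betti numbers are the ranks computed in Theorem \ref{thm:crys}. The dimension of $\Pic X$ is $b_1/2$, and its tangent space at the origin is $H^1(X,\cO_X)$. So $\Pic X$ is reduced if and only if $\dim H^1(X,\cO_X)=b_1/2$. By Lemmas \ref{lem:modules} and \ref{lem:bounded}(1), the module $S/J$ is $b$-bounded for a moderate $b$. Lemmas \ref{lem:cech} and \ref{lem:lag}(2) therefore compute $H^1(X,\cO_X)$ in the stated time.
\end{proof}

\subsection{Flat and Logarithmic Cohomology}

Over $\bar k$, flat cohomology can be infinite in degrees at least two. For this reason we compute it over the finite field.

\MainFlat
\begin{proof}
Let $M$ be a finitely generated $W$-module with a semilinear endomorphism $\varphi$. It is the direct sum of a part $M_{\mathrm{ur}}$ on which $\varphi$ is bijective and a part on which $\varphi$ is topologically nilpotent. By Lang's theorem, $\varphi-1$ is surjective on $M\otimes W(\bar k)$, and
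\begin{equation}\label{eq:lang}
(M\otimes W(\bar k))^{\varphi=1}\otimes_{\Z_p}W(\bar k)\cong M_{\mathrm{ur}}\otimes W(\bar k).
\end{equation}
If $M$ has finite length $e$, then $M_{\mathrm{ur}}=\varphi^e(M)$. For $M=H^i_\crys(X/W)$, the group of fixed points in \eqref{eq:lang} is $H^i_\et(X_{\bar k},\Z_p)$ \cite[II.5]{Ill79}. Its rank and elementary divisors can thus be read from $(M/p^{\varepsilon+1})_{\mathrm{ur}}$, which Theorem \ref{thm:frobenius} provides.

For the logarithmic groups, we may assume that $0\le j\le n$. On the \'etale site of $X$, we have
\[
W_N\Omega^j_{\log}[-j]\simeq\fib\bigl(p^{-j}\varphi-1\colon\cN^j\to W\Omega^\bullet\bigr)/p^N
\]
by \cite[Proposition 8.4]{BMS} and \cite[I.5.7]{Ill79}. By \eqref{eq:gr}, both terms modulo $p^N$ are built from finitely many coherent sheaves. So the affine cover $(X_I)$ computes their \'etale cohomology. Applying the isomorphism (W2), we find that $H^i_\et(X,W_N\Omega^j_{\log})=H^{i+j}(A)$, where
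\[
A=\fib\bigl(p^{-j}\varphi-1\colon\Cech(\Fil^j\cW)\to\Cech(\Fil^0\cW)\bigr)/p^N.
\]
Define $A_m$ in the same way with $\bK_m$ in place of $\cW$, and put
\[
A_{m,t}=\fib\bigl(p^{-j}\varphi-1\colon\Cech_t(\Fil^j\bK_m)\to\Cech_{p(t+r)}(\Fil^0\bK_m)\bigr)/p^N.
\]
By Propositions \ref{prop:convergence} and \ref{prop:poles}, Lemma \ref{lem:two} applies with lags that are moderate in $N$ and $p$. By Lemma \ref{lem:matrices}, the $A_{m,t}$ are explicit complexes of finite $\Z/p^N$-modules. This computes $H^*(A)$. Finally, $H^i_\fppf(X,\mmu_{p^N})\cong H^{i-1}_\et(X,W_N\Omega^1_{\log})$ by \cite[II.5]{Ill79}.
\end{proof}

\subsection{\'Etale Cohomology of Arbitrary Varieties}

The bounds of Section \ref{sec:numerical} use smoothness. For constant coefficients we can avoid them with a Koszul complex, because Frobenius is nilpotent on higher Koszul homology.

Let $Z\subset\PP^r_k$ be any closed subscheme, defined by the reductions of forms $f_1,\dots,f_s\in S$. Introduce variables $z_l$ and exterior variables $e_l$ of degree $\deg f_l$. Let $\bE(f)$ be the Koszul complex
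\[
\bE(f)=S[z]/(p,z)^N\otimes{\textstyle\bigwedge}(e_1,\dots,e_s),\qquad\partial e_l=z_l-f_l,
\]
placed in non-positive cohomological degrees. Write $\varphi(f_l)=f_l^p+pg_l$, and extend $\varphi$ multiplicatively by
\[
\varphi(z_l)=z_l^p+pg_l,\qquad\varphi(e_l)=\frac{z_l^p-f_l^p}{z_l-f_l}\,e_l.
\]
This is a map of complexes that multiplies degrees by $p$. It induces an endomorphism of the associated complex $\mathscr E$ of sheaves on the \'etale site of $\PP^r_{W_N(\bar k)}$, which we identify with that of $\PP^r_{\bar k}$.

\begin{lemma}\label{lem:artin}
The complex $\fib(\varphi-1\colon\mathscr E\to\mathscr E)$ is quasi-isomorphic to the direct image of the constant sheaf $\Z/p^N$ on $Z_{\bar k}$, with generator $1$.
\end{lemma}
\begin{proof}
Outside $Z$, some $z_l-f_l$ is locally invertible, so $\mathscr E$ is acyclic. At points of $Z$, filter $\Z/p^N$ by the powers of $p$, and filter $\mathscr E$ by the powers of $(p,z)$. For $j<N$, the $j$-th graded piece of $\mathscr E$ is a sum of twists of the Koszul complex $\mathscr K(f)$ of $f$ on $\PP^r_{\bar k}$. The summands are indexed by the monomials $p^{j-|\alpha|}z^\alpha$.

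Since $\varphi(z_l)\equiv pg_l$ modulo $(p,z)^2$, the image of $\varphi$ lies in the summand $p^j\mathscr K(f)$. So only this summand contributes to the fiber of $\varphi-1$. On it, $\varphi^\nu$ factors through the natural map $\mathscr K(f^{p^\nu})\to\mathscr K(f)$. For large $\nu$, this map is zero on all higher homology sheaves \cite[Lemma 2.5]{Hartshorne}. On the remaining homology sheaf $\cO_Z$, the map $\varphi$ is the $p$-th power. By the Artin--Schreier sequence, the fiber on the $j$-th graded piece is $\F_p$, generated by $p^j$.
\end{proof}

\MainEtale
\begin{proof}
Let $k$ be the perfect closure of $k_0$. Let $f$ be lifts of the equations of $Z$, and let $f'$ consist of $f$ together with lifts of the equations of $Z'$. Put $\bE=\fib(\bE(f)\to\bE(f'))$. The terms of $\bE$ are sums of modules $(S/p^j)(-v)$ with $j\le N$ and $0\le v\le(N+s)\delta$. There are at most $2(2N)^s$ summands in total. In particular, the terms are $(N+s)\delta$-bounded.

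By Lemma \ref{lem:cech}, the total complexes $C_t(\bE)$ converge to $C_\infty(\bE)$ with lag $(s+2)(r+1)(N+s)\delta$. Frobenius maps $C_t(\bE)$ to $C_{pt}(\bE)$. Hence Lemma \ref{lem:lag}(2) computes the finite-length module $M^i=H^i(C_\infty(\bE))$ together with $\varphi$. If $k$ is finite, this takes the stated time.

The consequences of Lang's theorem recalled above hold over any perfect field. In particular, $\varphi-1$ is surjective on $M^{i-1}\otimes W(\bar k)$. So Lemma \ref{lem:artin} gives a Galois-equivariant isomorphism
\[
H^i_c(U_{\bar k},\Z/p^N)\cong(M^i\otimes W(\bar k))^{\varphi=1}.
\]
By \eqref{eq:lang}, this group has the same elementary divisors as $M^i_{\mathrm{ur}}$. To obtain the Galois action, write the equation $\varphi(v)=v$ in Witt coordinates. After raising the equations to a suitable $p$-power, this is a polynomial system over $k_0$ with finitely many solutions. As in \cite[\S7.1]{KV}, Gr\"obner bases and factorization yield a splitting field, the solutions, and the action of the automorphisms of that field on them.
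\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber73} P. Berthelot, \emph{Sur le ``th\'eor\`eme de Lefschetz faible'' en cohomologie cristalline}, C. R. Acad. Sci. Paris S\'er. A \textbf{277} (1973), 955--958.

\bibitem{Ber74} P. Berthelot, \emph{Cohomologie cristalline des sch\'emas de caract\'eristique $p>0$}, Lecture Notes in Math. 407, Springer, 1974.

\bibitem{BO} P. Berthelot and A. Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem{BLM} B. Bhatt, J. Lurie, and A. Mathew, \emph{Revisiting the de Rham--Witt complex}, Ast\'erisque \textbf{424} (2021).

\bibitem{BMS} B. Bhatt, M. Morrow, and P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019), 199--310.

\bibitem{Booher} J. Booher, \emph{Computing crystalline cohomology and $p$-divisible groups for curves over finite fields}, arXiv:2601.14006.

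\bibitem{Del68} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968), 107--126.

\bibitem{WeilI} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974), 273--307.

\bibitem{WeilII} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{Del12} P. Deligne, \emph{Finitude de l'extension de $\mathbb Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. \textbf{12} (2012), 497--514.

\bibitem{FM} J.-M. Fontaine and W. Messing, \emph{$p$-adic periods and $p$-adic \'etale cohomology}, Contemp. Math. \textbf{67} (1987), 179--207.

\bibitem{Gabber} O. Gabber, \emph{Sur la torsion dans la cohomologie $\ell$-adique d'une vari\'et\'e}, C. R. Acad. Sci. Paris S\'er. I \textbf{297} (1983), 179--182.

\bibitem{GL} O. Gabber and S. Li, \emph{Bounding crystalline torsion from \'etale torsion}, arXiv:2506.13543.

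\bibitem{Hartshorne} R. Hartshorne, \emph{Local cohomology}, Lecture Notes in Math. 41, Springer, 1967.

\bibitem{Harvey} D. Harvey, \emph{Computing zeta functions of arithmetic schemes}, Proc. Lond. Math. Soc. \textbf{111} (2015), 1379--1401.

\bibitem{Heintz} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983), 239--277.

\bibitem{Ill79} L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979), 501--661.

\bibitem{Ill94} L. Illusie, \emph{Crystalline cohomology}, in Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1 (1994), 43--70.

\bibitem{Katz} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem{KM} N. M. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974), 73--77.

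\bibitem{Kudo} M. Kudo, \emph{Computing representation matrices for the action of Frobenius to cohomology groups}, arXiv:1704.08110.

\bibitem{KVgcd} H. J. Kweon and M. Venkatesh, \emph{Bornes de torsion et un th\'eor\`eme effectif du pgcd}, arXiv:2511.00431.

\bibitem{KV} H. J. Kweon and M. Venkatesh, \emph{Computing Picard schemes}, arXiv:2601.16505.

\bibitem{LW} A. G. B. Lauder and D. Wan, \emph{Counting points on varieties over finite fields of small characteristic}, in Algorithmic Number Theory, MSRI Publ. 44 (2008), 579--612.

\bibitem{LM} C. Levrat and R. Mu\~noz-Bertrand, \emph{Effective Artin--Schreier--Witt theory for curves}, arXiv:2509.10633.

\bibitem{MO} D. A. Madore and F. Orgogozo, \emph{Calculabilit\'e de la cohomologie \'etale modulo $\ell$}, Algebra Number Theory \textbf{9} (2015), 1647--1739.

\bibitem{NS} U. Nagel and P. Schenzel, \emph{Cohomological annihilators and Castelnuovo--Mumford regularity}, Contemp. Math. \textbf{159} (1994), 307--328.

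\bibitem{PTL} B. Poonen, D. Testa, and R. van Luijk, \emph{Computing N\'eron--Severi groups and cycle class groups}, Compos. Math. \textbf{151} (2015), 713--734.

\bibitem{RSV} D. Roy, N. Saxena, and M. Venkatesh, \emph{Complexity of counting points on curves, and the factor $P_1(T)$ of the zeta function of surfaces}, arXiv:2511.02262.

\bibitem{Sch} P. Scheiblechner, \emph{Castelnuovo--Mumford regularity and computing the de Rham cohomology of smooth projective varieties}, Found. Comput. Math. \textbf{12} (2012), 541--571.

\end{thebibliography}
\end{document}
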